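# Bernoulli flows as limits of periodic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fayad and Katok obtained mixing flows as smooth limits of conjugates of the periodic subactions of a $\mathbb T^3$ action. We show that a circle action suffices on every compact connected manifold of dimension at least three, and that the limit can be a Bernoulli flow exactly when the dimension is at least four. In dimension at least five, Bernoulli diffeomorphisms are dense in the closure of the conjugacy class of every Liouville rotation.

## 1. Periodic approximation and stochastic behavior

The approximation by conjugation method [AK] produces volume preserving systems as smooth limits of periodic ones. A typical limit is rigid, so it has zero entropy and does not mix. We ask how far from this behavior a limit of periodic flows can be.

### 1.1. Closure of conjugates

Smooth means $C^\infty$. Let $M$ be a compact connected manifold of dimension $m$, possibly with boundary, with a smooth probability volume $\mu$. Let $\mathcal S=\{S_v\}$ be a nontrivial smooth action of $\mathbb T^k$ preserving $\mu$. We identify a flow $Y^t$ with its vector field $Y$.

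Let $\mathcal P$ be the $C^\infty$ closure of the periodic flows $HS_{t\gamma}H^{-1}$, where $\gamma\in\mathbb Q^k$ and the diffeomorphism $H$ preserves $\mu$. For $k=1$, let $\mathcal A_\alpha$ be the closure of the maps $HS_\alpha H^{-1}$.

Fayad and Katok [FK, Theorem 6.2] proved that $\mathcal P$ contains a mixing flow for an effective action of $\mathbb T^3$. Their starting point was the mixing time changes of [F], and the example of $\mathbb T^2$ led them to regard rank three as optimal for flows. For diffeomorphisms, $\mathcal A_\alpha$ contains weakly mixing maps for every Liouville $\alpha$ when $m\ge2$ [FS]. Recently Wang, Yu and Zhou [WYZ] found mixing maps of zero entropy in $\mathcal A_\alpha$ on the disc, the sphere and tori, for a class of Liouville numbers.

Bernoulli flows exist on all compact manifolds of dimension at least three [HPT]. Those flows are nonuniformly hyperbolic, and a flow with a hyperbolic closed orbit cannot lie in $\mathcal P$. We know of no earlier Bernoulli system in any of these closures.

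### 1.2. Formulation of results

**Theorem 1.1.** *Let $\mathcal S$ be a nontrivial action of a torus of any rank $k\ge1$.*

*(a) If $m\ge3$, then $\mathcal P$ contains a flow which is mixing for $\mu$.*

*(b) $\mathcal P$ contains a flow which is Bernoulli for $\mu$ if and only if $m\ge4$.*

Part (a) fails on the two-sphere by the Poincaré–Bendixson theorem. Rescaling time in (b) gives every finite positive entropy. The flows we construct have a null set of fixed points. With one more dimension we also obtain perturbations of any element of the action.

**Theorem 1.2.** *Let $m\ge5$.*

*(a) If $k=1$ and $\alpha$ is Liouville, Bernoulli diffeomorphisms are dense in $\mathcal A_\alpha$.*

*(b) If $k\ge2$ and the action is effective, Bernoulli flows are dense in $\mathcal P$.*

### 1.3. Plan of the construction

In Section 2 we show that a reversible flow with a suitable first integral lies in $\mathcal P$, whatever its entropy. A slow drift across the level sets makes the flow cancel against its mirror image, as in Wilson's plug [W].

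Section 3 treats dimension three. It alternates between two directions of stretch, as in [F], and uses quarter turns, as in [FS].

In Section 4 we start with a special flow over a torus extension of Katok's map [K1]. Combining that map with Rudolph's theorem [R] is an idea of [BFK]. We insert a flat stopping set, reminiscent of Kochergin's flows [Ko], whose delay is a measurable coboundary. The flow therefore stays Bernoulli, while arbitrarily small perturbations near the stopping set create the required first integral.

Section 5 proves Theorem 1.2.

## 2. A criterion for approximation by periodic flows

Passing to a circle subgroup and dividing by the kernel, we assume until Section 5 that $\mathcal S$ is an effective circle action, with generator $X$. The interior points with trivial stabilizer form a set of full measure. This set is a principal bundle over a connected manifold $O$, which inherits a probability volume. In a local trivialization, $\mu$ is the product of this volume with Haar measure.

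### 2.1. Embeddings

We use the following standard consequences of Moser's theorem [M].

**Lemma 2.1.** *Let $N$ be a connected manifold without boundary, with a probability volume. Let $L$ be a compact connected manifold with corners of the same dimension.*

1. *If $L$ carries a volume of mass less than $1$, every embedding $L\to N$ is isotopic to a volume preserving one.*
2. *If $\partial L$ is connected, two isotopic volume preserving embeddings of $L$ differ by a compactly supported volume preserving diffeomorphism of $N$.*
3. *If $\partial L$ is connected and $\operatorname{int}L$ carries a probability volume, every embedding of $\operatorname{int}L$ is isotopic on compact sets to a volume preserving one. The image of the latter has full measure.*

*Proof.* For (1), extend the image volume to a probability volume which agrees with that of $N$ outside a compact set, and apply Moser's theorem. For (2), extend the isotopy to $N$ and apply Moser's theorem on the complement of the image, which is connected. For (3), exhaust $\operatorname{int}L$ by smaller copies of $L$. Embed each by (1), and use (2) to make each embedding extend the preceding one. ∎

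The proofs are equivariant for a free circle action, since one can work on the quotient and lift.

### 2.2. Shears

The next lemma is an analogue of the horocycle example in [FK, §2.3].

**Lemma 2.2.** *Suppose a region of $M$ has the form $U\times I$, with $I$ an interval with coordinate $\tau$, and that there $\mu$ is a product volume and $X=c\,\partial_\tau$ for a constant $c>0$. Let $Z$ generate a volume preserving flow on $U$. Let $b$ be compactly supported in the interior of $U\times I$, with $Zb=0$ and $\int b\,d\tau=0$. Then $bZ\in\mathcal P$.*

*Proof.* Let $A$ be the compactly supported primitive of $b$ in $\tau$. The time one map $G$ of $AZ/(c\gamma)$ preserves $\mu$, and $G_*(\gamma X)=\gamma X+bZ$. Let $\gamma\to0$. ∎

### 2.3. Reversible flows with a first integral

Let $m\ge4$ and $d=m-4$. Let $D$ be the open unit disc, with the reflection $F(z_1,z_2)=(-z_1,z_2)$. Set
$$\Omega=\mathbb T^2\times D\times\mathbb T^d,\qquad J(s,x,z,y)=(-s,-x,Fz,y).$$
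The coordinates $\theta=z_1/\sqrt{1-z_2^2}$ and $\zeta=z_2$ identify $D$ with $(-1,1)^2$. Then $\Omega=(-1,1)\times\Sigma$ and $J(\theta,p)=(-\theta,jp)$, where
$$\Sigma=\mathbb T^2\times(-1,1)\times\mathbb T^d,\qquad j(s,x,\zeta,y)=(-s,-x,\zeta,y).$$

We embed $\Sigma$ in $\mathbb R^{m-1}$ so that $j$ becomes the rotation by $\pi$ of the first two coordinates. For $d=0$, take a thickened torus of revolution and the half turn about an axis in its equatorial plane. To increase $d$ by one, translate the image into the half space where the last coordinate is positive, and spin that half space about its boundary.

After scaling, $\Sigma$ is relatively compact in the interior of $B=\mathbb D^{m-2}\times[-1,1]$. Denote the last coordinate by $\tau$, and put
$$V=(\mathbb R\times B)/\big((\theta+2,p)\sim(\theta,jp)\big)=V_0\times[-1,1].$$
Since $j$ is a rotation, $V_0$ is a solid torus $\mathbb T\times\mathbb D^{m-2}$. Embed $V_0$ in a coordinate ball of $O$, and embed $V$ above it so that the $\tau$-segments lie on orbits of $X$. The inclusion $\Omega\subset V$ gives a reference embedding $\iota_0:\Omega\to M$.

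**Proposition 2.3.** *Let $\iota:\Omega\to\operatorname{int}M$ be an embedding, isotopic to $\iota_0$ on compact sets, such that $\nu=\iota^*\mu$ is $J$-invariant. Let $Y$ be a compactly supported vector field on $\Omega$ which preserves $\nu$ and satisfies*
$$J_*Y=-Y,\qquad Y\theta=0.$$
*Then $\iota_*Y\in\mathcal P$.*

*Proof.* We first normalize the volume. Choose $r<1$ so that $L=[-r,r]\times\Sigma_r$, with $\Sigma_r=\{|\zeta|\le r\}$, contains the support of $Y$ in its interior. Its boundary is connected, and $\nu(L)<1$.

Fix $r'\in(\nu(L),1)$. After an odd reparametrization, $\theta$ is uniformly distributed on $[-r',r']$. Solving a divergence equation on each slice gives a $\nu$-preserving field $Z$ with $Z\theta=1$, tangent to the lateral boundary. Replace $Z$ by $(Z-J_*Z)/2$. Its flow gives $J$-equivariant coordinates in which $\nu=d\theta\times\nu_\Sigma$, where $\nu_\Sigma$ is $j$-invariant and has mass less than $1/2$.

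By Moser's theorem, applied $j$-equivariantly in $B$, we may assume that $\nu_\Sigma$ is the restriction of a multiple of Lebesgue measure which gives $B$ mass less than $1/2$. Then $V$ has mass less than $1$. By Lemma 2.1(1), applied to $V_0\subset O$, the embedding of $V$ is isotopic to a volume preserving one with $X=c\,\partial_\tau$. None of these operations changes the isotopy class of $L\to M$. By Lemma 2.1(2), it suffices to prove the proposition for this last embedding.

Write $Y_\theta$ for the restriction of $Y$ to a slice, extended by zero to $B$. For $\gamma\ne0$, define volume preserving diffeomorphisms of $B$ by
$$\partial_\theta G_\theta=\gamma^{-1}Y_\theta\circ G_\theta,\qquad G_0=\mathrm{Id}.$$
Since $Y_{-\theta}=-j_*Y_\theta$, we have $G_{-\theta}=jG_\theta j$. Hence $G(\theta,p)=(\theta,G_\theta p)$, $|\theta|\le1$, respects the gluing $(1,p)\sim(-1,jp)$. It defines a volume preserving diffeomorphism of $V$, which extends to $M$ by the identity.

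Choose a $j$-invariant function $b$, compactly supported in $\operatorname{int}B$, with $b=1$ on $\Sigma_r$ and $\int b\,d\tau=0$. Then
$$G_*(\gamma b\,\partial_\theta)=\gamma b\,\partial_\theta+Y.$$
The left side lies in $\mathcal P$ by Lemma 2.2. Let $\gamma\to0$. ∎

## 3. Flows on three-dimensional manifolds

### 3.1. Reduction to $\mathbb T^2\times(0,1)$

Let $m=3$. Lemma 2.1(3) fills $O$ with an open disc, and hence with an open annulus. The bundle is trivial over this annulus. So $M$ contains, with full measure, a copy of $\mathbb T\times\Delta$. Here $\Delta$ is an open unit square, and $X=\partial_\tau$ is one of its coordinate fields.

Fill $\Delta$ with an annulus in the same way. We obtain volume preserving coordinates $(\varphi,\psi,r)\in\mathbb T^2\times(0,1)$ on a set of full measure, where $(\psi,r)$ describes the point of $\Delta$.

### 3.2. The successive conjugations

At step $n$, write $(x,y)=(\varphi,\psi)$ if $n$ is even and $(x,y)=(\psi,\varphi)$ if $n$ is odd. We construct intervals $I_n=[\eta_n,1-\eta_n]$ with $\eta_n\le4^{-n}$, numbers $\delta_n>0$, and flows
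$$Y_n=(H_n)_*\big(a_n(y,r)\,\partial_x\big).$$
The volume preserving diffeomorphism $H_n$ and the function $a_n$ have compact support, and
$$\int a_n\,dy=0,\qquad a_n=\delta_n(1+y)\quad\text{on }Q_n=\{y,r\in I_n\}.\tag{3.1}$$
Start at $n=1$ with any such data.

Given step $n$, choose $I_{n+1}$ with $\operatorname{supp}a_n\subset\mathbb T\times\operatorname{int}I_{n+1}$, and a slightly larger concentric interval $I'\subset(0,1)$. Let $h$ be a compactly supported area preserving diffeomorphism of $(0,1)^2$ equal to $(x,r)\mapsto(1-r,x)$ on $I'\times I'$. We view it as a map of the annulus and let it act trivially on $y$.

Every curve $h(\mathbb T\times\{r\})$ leaves $\mathbb T\times I_{n+1}$. This is clear for $r\in I'$. For other $r$ it holds because the curve is essential and misses $I'\times I'$. A partition of unity in $r$ therefore gives a compactly supported function $b(x,r)$ with
$$b=1+r\ \text{ on }\mathbb T\times I_{n+1},\qquad \int b\circ h\,dx=0\ \text{ for all }r.$$

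Let $A(y,r)=\int_0^ya_n$ and
$$G_\delta(x,y,r)=\Big(x+\frac{A(y,r)}{\delta(1+r)},\,y,\,r\Big).$$
Then
$$(G_\delta)_*(\delta b\,\partial_y)=a_n\partial_x+\delta b\,\partial_y=:Z_\delta.\tag{3.2}$$
For a small $\delta=\delta_{n+1}$, put $H_{n+1}=H_nG_\delta h$ and $a_{n+1}=\delta\,b\circ h$. Then (3.1) holds at step $n+1$, and $Y_{n+1}=(H_n)_*Z_\delta$. If the $\delta_n$ decrease fast enough, $Y_n$ converges smoothly on $M$ to a flow $Y$.

For odd $n$, the identity (3.2) holds for every $b\in C_c^\infty(\Delta)$ equal to $1+r$ on $\mathbb T\times I_{n+1}$. We may take such a $b$ with $\int b\,d\tau=0$, and then $\delta b\,\partial_\varphi\in\mathcal P$ by Lemma 2.2. Letting $\delta\to0$ gives $Y_n\in\mathcal P$. Hence $Y\in\mathcal P$.

### 3.3. Proof of mixing

Let $E_x$ and $E_y$ denote averaging in $x$ and in $y$, and let $\|s\|$ be the distance from $s$ to $\mathbb Z$.

**Lemma 3.1.** *Let $g\in L^2$ be supported in $Q_n$, with $E_xg=0$. Put $c_\delta(t)=\langle g\circ Z_\delta^t,g\rangle$. Then $c_0(t)\to0$ as $|t|\to\infty$. Moreover, as $\delta\to0$,*
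$$\sup_t|c_\delta(t)-c_0(t)|\to0,\qquad \|E_y(g\circ G_\delta)\|_2\to0.$$

*Proof.* It suffices to treat the functions $1_{Q_n}e^{2\pi i(kx+ly)}v(r)$, with $k\ne0$ and $v$ bounded, and their mutual correlations.

For $r\in I_n$, the map $Z^t_\delta$ adds $s=t\delta(1+r)$ to $y$, and adds $(A(y+s,r)-A(y,r))/(\delta(1+r))$ to $x$. The set where $y$ and $y+s$ both lie in $I_n$ modulo $1$ consists of at most two intervals. On each of them the shift of $x$ is affine in $y$, with slope at least $\delta_n\|s\|/(2\delta)$ in modulus. Integration in $y$ bounds the correlation by
$$C\int_0^1\min\Big(1,\frac{\delta}{\|t\delta(1+r)\|}\Big)dr\le C'\Big(\frac1{|t|}+\delta\log\frac1\delta\Big).$$
The two terms correspond to $|t|\delta\le1/4$ and $|t|\delta>1/4$. Since $c_\delta\to c_0$ uniformly on bounded intervals, the statements on correlations follow.

The last statement follows from the Riemann–Lebesgue lemma, because $\partial_yA\ne0$ on $Q_n$. ∎

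Fix a countable dense family of bounded functions in $L^2_0(\mu)$. For $f$ in the family, let $f_n=f\circ H_n$ and $g_n=1_{Q_n}(f_n-E_xf_n)$. Choose $\delta_{n+1}$ so that, for the first $n$ functions of the family, both quantities displayed in Lemma 3.1 are less than $2^{-n}$ for $g=g_n$.

The following estimates hold in $L^2$ for fixed $f$ and large $n$. We have $f_n=g_n+E_xf_n+O(2^{-n})$. Put $m_n(r)=E_xE_yf_n$. Since $E_xf_n$ is invariant under $G_\delta$,
$$E_yf_{n+1}=m_n\circ h+O(2^{-n}).\tag{3.3}$$
On $I_{n+1}^2$ we have $m_n\circ h=m_n(x)$, and $m_n$ is uniformly bounded with mean zero. Averaging (3.3) in $x$ gives $m_{n+1}=O(2^{-n})$. Substituting this bound back into (3.3), and recalling that $x$ and $y$ exchange roles at each step, we obtain $f_n=g_n+O(2^{-n})$.

Thus $C_n(t)=\langle f\circ Y_n^t,f\rangle$ satisfies
$$\sup_t|C_{n+1}(t)-C_n(t)|=O(2^{-n}),\qquad \limsup_{|t|\to\infty}|C_n(t)|=O(2^{-n}).$$
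It follows that $\langle f\circ Y^t,f\rangle\to0$. This proves Theorem 1.1(a) for $m=3$.

### 3.4. Absence of Bernoulli flows

Suppose $\mu$ is ergodic with positive entropy for $Y$. By Ruelle's inequality for $Y$ and $-Y$, there are a positive and a negative exponent besides the zero exponent of the flow direction. So $m\ge3$, and for $m=3$ the measure is hyperbolic.

In that case Katok's closing argument [K2] gives a hyperbolic closed orbit. Its extension to flows with zeros is developed in [LLL], and we recall why zeros do no harm. The holonomy between the normal discs at $p$ and $Y^1p$ is defined on a disc of radius $c|Y(p)|$, with second derivatives $O(|Y(p)|^{-1})$. The function $\log|Y|$ has bounded increments along orbits, so $n^{-1}\log|Y(Y^np)|\to0$ almost everywhere. The holonomies therefore admit tempered Lyapunov charts. A long and close return to a Pesin block gives a return map which sends a chart hyperbolically across itself, and so has a hyperbolic fixed point.

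A hyperbolic closed orbit persists under perturbation, and periodic flows have none. Hence $\mathcal P$ contains no Bernoulli flow when $m\le3$.

## 4. Bernoulli flows in dimension at least four

We keep the notation of §2.3. A function on $D$ is called even or odd according to its behavior under $F$.

### 4.1. A family of reversible flows

We represent $s\in\mathbb T$ in $[-1/2,1/2]$ and put $\omega=(\sqrt5-1)/2$. Fix the following smooth functions:

- an even function $\beta$, nonincreasing on $\mathbb R_+$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$;
- an even function $\chi(s)\ge0$ with integral $1$, supported in $1/6<|s|<1/4$;
- an odd function $a:\mathbb R\to\mathbb R$ vanishing on $[-1/4,1/4]$, with $a(s+1)=a(s)+\omega$.

In §4.3 we choose compactly supported functions $\psi:D\to\mathbb R$ and $w:D\to\mathbb R^d$. The function $\psi$ will be even with zero integral, $w$ will be odd, and $f=1+\chi\psi$ will be positive.

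Let $v\ge0$ be a radial function on $D$, and let $K(s,x,z)$ satisfy $K\circ J=K$. Let $\Phi(s,x,z)$ be a multivalued function with single valued differential and $\Phi\circ J=-\Phi$. Assume that $\Phi$ does not depend on $z$ wherever $K\neq0$. Define
$$Y[v,\Phi,K]=\frac1f\Big(v\,(\Phi_x\partial_s-\Phi_s\partial_x)+\Phi_x\nabla^\perp K+v\,\Phi_x\,\chi\,w\cdot\partial_y\Big),\tag{4.1}$$
where $\nabla^\perp K$ is the Hamiltonian field of $K$ in the variable $z$ for the area $dz$.

Each of the three terms in parentheses is divergence free and is reversed by $J$. So (4.1) preserves $f\cdot\mathrm{Leb}$ and is reversed by $J$. It also annihilates $\Phi$ and commutes with translations in $y$.

### 4.2. The fiber map

By Lemma 2.1(3), embed $\Omega$, with normalized Lebesgue measure, as a subset of full measure of $M$, in the isotopy class of $\iota_0$.

Choose radial cutoff functions $\kappa_n$ exhausting $D$, with $\kappa_{n+1}=1$ near $\operatorname{supp}\kappa_n$. Put $Y_n=Y[\kappa_{n+1}v,\Phi,\kappa_nK]$. The field $Y_{n+1}-Y_n$ is supported over a compact annulus $A_n\subset D$. If $d\Phi$ has bounded derivatives of all orders, then for $n>l$
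$$\|Y_{n+1}-Y_n\|_{C^l(M)}\le C_lN_n\big(\|v\|_{C^n(A_n)}+\|K\|_{C^n(A_n)}\big).\tag{4.2}$$
Here $C_l$ depends on $\Phi,f,w$, while $N_n\ge1$ depends only on the embedding and the cutoffs.

Fix a smooth radial function $0<v\le1$ on $D$ with $\|v\|_{C^n(A_n)}\le2^{-n}/N_n$ for large $n$. It is flat at $\partial D$.

**Lemma 4.1.** *There is a smooth function $K(s,z)$ on $\mathbb T\times D$ with the following properties.*

1. *$K=0$ for $|s|\le1/4$, and $K(-s,Fz)=K(s,z)$.*
2. *$\|K\|_{C^n(A_n)}\le2^{-n}/N_n$ for large $n$, and every derivative of $K$ is $O(\exp(-v^{-2}))$.*
3. *If $g_s$ is the isotopy generated by $v^{-1}\nabla^\perp K$, with $g_0=\mathrm{Id}$, then $g=g_1$ is Bernoulli for $v\,dz$.*

*Proof.* We use Katok's construction [K1] (see also [GK]). It starts from a hyperbolic automorphism of the two-torus fixing the four points of order at most two. It slows down the local linear flow near these points by a radial factor, and restores the area by a radial change of coordinates. It then divides by $\pm\mathrm{Id}$ and blows up one of the four points to a circle.

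The result is a smooth area preserving Bernoulli map of the disc. Near the boundary it is the time one map of a Hamiltonian $k(\varrho)\cos\vartheta$ in action-angle coordinates, with $\varrho=0$ on the boundary. The choice of the slowing factor makes $k$ as flat at $0$ as we wish.

Apply this to $\operatorname{diag}(3+2\sqrt2,\,3-2\sqrt2)$, acting on the quotient of $\mathbb R^2$ by the lattice $\{(p+q\sqrt2,\,p-q\sqrt2):p,q\in\mathbb Z\}$. Exchanging the two coordinates conjugates this automorphism to its inverse, and each step of the construction respects this symmetry. Identify the resulting disc equivariantly with $(D,v\,dz)$, matching the action-angle coordinates near the boundary up to scale. We obtain a Bernoulli map $g$ with $FgF=g^{-1}$. Near $\partial D$ it is the time one map of an even Hamiltonian $K_0$, which is as flat as we wish.

Cut $K_0$ off away from the boundary, and let $k_0$ be its time $1/2$ map. Then $k_0Fgk_0^{-1}$ is an area preserving, orientation reversing involution which equals $F$ near $\partial D$. Straightening its arc of fixed points and applying Moser's theorem equivariantly, we write it as $k_1^{-1}Fk_1$, with $k_1$ area preserving and compactly supported. By [S] and [M], $k_1$ is the endpoint of a compactly supported Hamiltonian isotopy.

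Define $K$ for $1/4<s<1/2$ by running these two isotopies, so that $g_{1/2}=k_1k_0$, and extend $K$ by (1). Then $g_{-s}=Fg_sF$, and $g_1=Fg_{1/2}^{-1}Fg_{1/2}=g$. ∎

By (2), each $g_s$ is smooth on the closed disc.

### 4.3. The model flow

Let $\hat Y=Y[v,\,x-a(s),\,K]$. On the section $s=-1/4$ it is the special flow over
$$T(z,x,y)=(gz,\ x+\omega,\ y+w(z)),$$
with invariant measure $v\,dz\,dx\,dy$, under the function
$$r(z)=r_0(z)+\frac{\psi(z)}{v(z)},\qquad r_0(z)=\int_{-1/4}^{3/4}\frac{ds}{v(g_sz)}.$$

**Proposition 4.2.** *The functions $\psi$ and $w$ can be chosen so that $\hat Y$ is weakly mixing.*

*Proof.* We use the Hopf argument on quadrilaterals. The map $g$ has positive entropy, hence nonzero exponents. Take a compact Pesin block $\Lambda\subset D$ of positive measure, equal to the support of the restricted measure. Since $1/v$ is integrable for $v\,dz$, we may assume that $v(g^nz)\ge c_1/(1+|n|)$ for all $z\in\Lambda$ and $n\in\mathbb Z$.

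For nearby $z,z'\in\Lambda$, let
$$p=W^s_{\rm loc}(z)\cap W^u_{\rm loc}(z'),\qquad p'=W^s_{\rm loc}(z')\cap W^u_{\rm loc}(z).$$
For a smooth function $c$ with $|\nabla c|=O(v^{-2})$, set
$$\Delta_c(z,z')=\sum_{n\in\mathbb Z}\big(c(g^nz)-c(g^np)+c(g^nz')-c(g^np')\big).$$
Pair the points along stable curves for $n\ge0$ and along unstable curves for $n<0$. The $n$th term is then $O((1+n^2)\lambda^{|n|}|z-z'|)$ for some $\lambda<1$. So $\Delta_c$ is continuous and vanishes on the diagonal. The function $r_0$ satisfies the gradient bound, since $v/(v\circ g_s)$ is the Jacobian of $g_s$, which is bounded.

*Step 1.* Suppose that $\Theta\circ g=e^{i(c+\mathrm{const})}\Theta$ for a nonzero measurable function $\Theta$. We show that $\Delta_c$ vanishes near the diagonal of $\Lambda^2$.

By ergodicity we may assume $|\Theta|=1$. By the theorems of Lusin and Birkhoff, for typical points $z,p$ of one stable curve, $\Theta(g^nz)/\Theta(g^np)\to1$ along a subsequence. Hence
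$$\Theta(p)/\Theta(z)=\exp\Big(i\sum_{n\ge0}\big(c(g^nz)-c(g^np)\big)\Big).$$
There is an analogous formula on unstable curves. By absolute continuity, all four vertices are typical for almost every pair $(z,z')$. Multiplying the four formulas gives $\Delta_c\in2\pi\mathbb Z$ almost everywhere, and continuity gives the claim.

*Step 2.* On any neighborhood of the diagonal, the map $c\mapsto\Delta_c$ has infinite rank, both on even and on odd functions supported in a fixed closed disc whose interior contains $\Lambda$.

To see this, choose pairs $(z_i,z_i')$, $i\le N$, independently at random in the neighborhood, with vertices $p_i,p_i'$. By absolute continuity, $(p_i,p_i')$ has an absolutely continuous law. Given $z_i$, or given $z_i'$, the point $p_i$ has an absolutely continuous law on a curve. Periodic points form a null set, and so do the fixed points of the orientation reversing involutions $Fg^n$. Hence, almost surely:

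- no iterate of a vertex equals $p_i$ or $Fp_i$, apart from the trivial equality $g^0p_i=p_i$;
- by the Borel–Cantelli lemma, for large $|n|$ all the points $g^nz_l$ and $g^nz_l'$ are at distance at least $n^{-2}$ from $p_i$ and $Fp_i$.

Let $c_i(z)=\beta(|z-p_i|/\epsilon)\pm\beta(|z-Fp_i|/\epsilon)$. For large $|n|$, the $n$th term of $\Delta_{c_i}(z_l,z_l')$ vanishes unless $\epsilon\ge n^{-2}/4$. It is therefore $O(n^2\lambda^{|n|})$, uniformly in $\epsilon$. By dominated convergence, the matrix $\Delta_{c_i}(z_l,z_l')$ tends to $-\mathrm{Id}$ as $\epsilon\to0$. This proves the claim.

*Step 3.* Consider the condition that $\Delta_r,\Delta_{w_1},\dots,\Delta_{w_d}$ be linearly independent on a given neighborhood of the diagonal. It is open in $(\psi,w)$, and it is dense by Step 2. The constraint $\int\psi=0$ has codimension one and does not affect this. By Baire's theorem we can choose $(\psi,w)$, with $\psi$ small, so that the condition holds on every neighborhood.

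Expand an eigenfunction of $\hat Y$ of frequency $\lambda_0$ in a Fourier series in $(x,y)$. A nonzero coefficient $\Theta$ of index $(l_0,l)$ satisfies
$$\Theta\circ g=\exp\big(i(\lambda_0r-2\pi l\cdot w-2\pi l_0\omega)\big)\,\Theta.$$
Step 1 gives $\lambda_0=0$ and $l=0$. Since $g$ is weakly mixing, $l_0=0$ and $\Theta$ is constant. ∎

**Corollary 4.3.** *The flow $\hat Y$ is Bernoulli.*

*Proof.* We use two theorems.

- A weakly mixing smooth flow on a compact manifold, preserving a smooth hyperbolic measure for which its fixed points form a null set, is Bernoulli ([P]; see [BP]).
- A weakly mixing compact group extension of a Bernoulli transformation is Bernoulli [R].

The flow $\hat Y$ is a $\mathbb T^{d+1}$ extension of $W=f^{-1}(v\,\partial_s+\nabla^\perp K)$ on $\mathbb T\times D$. Since $v$ and $K$ are flat, collapsing $\partial D$ to a point makes $W$ a smooth volume preserving flow on $\mathbb T\times S^2$. It is weakly mixing, being a factor of $\hat Y$. Its entropy is positive by Abramov's formula, so the volume is hyperbolic by Ruelle's inequality. The first theorem applies to $W$, and the second then applies to each map $\hat Y^t$, $t\ne0$. ∎

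### 4.4. A stopping set whose delay is a coboundary

For large integers $k$, put
$$k'=k-\lfloor k^{2/3}\rfloor,\qquad \epsilon_k=2^{-k^{2/3}},\qquad \beta_k(\varphi)=2^k\epsilon_k\,\beta(2^k\varphi),\quad\varphi\in\mathbb T.$$

**Lemma 4.4.** *For large $k$ there is an odd smooth function $u_k$ on $\mathbb T$, with $\|u_k\|_{C^l}=O(2^{(l+2)k})$ and with support of measure at most $8/k^2$, such that*
$$\sigma_k(\varphi)=u_k(\varphi+\omega/2)-u_k(\varphi-\omega/2)$$
*is supported in $|\varphi|\le2^{-k'}$ and satisfies*
$$\sigma_k\ge\beta_k-k^{-3}\beta_{k'},\qquad \|\sigma_k\|_{C^l}=O(2^{(l+1)k}),\qquad\|\sigma_k\|_1\le8\epsilon_k.$$

*Proof.* Let $\mathcal N$ be the set of positive integers $n\le2^k/k^2$ with $\|n\omega\|\le2^{-k'-1}$. Let $u_k$ be the average over $n\in\mathcal N$ of
$$\frac12\sum_{i=1}^n\Big(\beta_k\big(\varphi-(i-\tfrac12)\omega\big)-\beta_k\big(\varphi+(i-\tfrac12)\omega\big)\Big).$$
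The sums telescope, and
$$\sigma_k(\varphi)=\beta_k(\varphi)-\frac1{2\#\mathcal N}\sum_{n\in\mathcal N}\big(\beta_k(\varphi+n\omega)+\beta_k(\varphi-n\omega)\big).$$

Since $\omega$ has bounded type, $\#\mathcal N\ge c\,2^{k-k'}/k^2$, and the points $\pm n\omega$ are $ck^22^{-k}$ apart. So the translates have disjoint supports, all contained in $|\varphi|\le2^{-k'}$. The subtracted term is thus at most
$$Ck^2(\epsilon_k/\epsilon_{k'})\,\beta_{k'}.$$
For large $k$ we have $\epsilon_k/\epsilon_{k'}\le2^{-k^{1/3}/2}$, which gives the lower bound on $\sigma_k$. The other assertions can be read from the two formulas. ∎

**Proposition 4.5.** *There is a smooth map $P:\mathbb T^2\times D\to\mathbb T$, with bounded derivatives of all orders, such that:*

1. *$P(s,\cdot,z)$ is an increasing homeomorphism fixing $0$, $P=x$ for $|s|\ge1/6$, and $P\circ J=-P$;*
2. *$P$ is flat along $\{|s|\le1/8,\ x=0\}$;*
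3. *the flow $Y=Y[v,\,P-a(s),\,K]$ is isomorphic to $\hat Y$, by an isomorphism commuting with translations in $y$.*

*Proof.* Choose even functions $0\le\chi_k(s)\le1$, equal to $1$ for $|s|\le\frac18+\frac1{k+1}$ and supported in $|s|\le\frac18+\frac1k$, whose derivatives grow polynomially in $k$.

Choose a smooth nondecreasing function $\lambda$ with $\lambda(t)=1$ for $t\le1/2$ and $\lambda(t)=t$ for $t\ge2$. Put $\rho_k=\lambda(kv)/v$. Then $1\le v\rho_k\le k$, and $\rho_k=k$ where $v\ge2/k$.

With $g_\pm=g_{\pm1/2}$, a large $k_0$ and a small $c_0>0$, define
$$\sigma(s,\varphi,z)=1+c_0\sum_{k\ge k_0}\chi_k(s)\,v(z)\Big(\rho_k(g_+z)\,u_k(\varphi+\tfrac\omega2)-\rho_k(g_-z)\,u_k(\varphi-\tfrac\omega2)\Big).\tag{4.3}$$
Each summand is $J$-invariant and has mean zero in $\varphi$.

*Removing $g_\pm$.* Write
$$\sigma=1+c_0\sum_{k\ge k_0}\chi_k\,\lambda(kv)\,\sigma_k+c_0R.$$
The coefficients appearing in $R$ are
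$$v\,(\rho_k\circ g_\pm-\rho_k)=\operatorname{Jac}(g_\pm)\,\lambda(k\,v\circ g_\pm)-\lambda(kv).$$
For large $k$ they vanish outside $\{v\le4/k\}$. On that set, Lemma 4.1(2) shows that each derivative of $g_\pm-\mathrm{Id}$ is $O(\exp(-ck^2))$. This decay dominates the growth of $\|u_k\|_{C^l}$. Hence $R$ is smooth and bounded, with bounded derivatives.

*A lower bound.* By Lemma 4.4,
$$\chi_k\lambda(kv)\sigma_k\ge\chi_k\beta_k-k^{-2}\chi_{k'}\beta_{k'}.$$
We may assume $\sum_{k\ge k_0}k^{-2}\le1/2$, and only finitely many terms have $k'<k_0$. So for small $c_0$,
$$\sigma\ge\frac12+\frac{c_0}2\sum_{k\ge k_0}\chi_k\beta_k.\tag{4.4}$$

*Definition of $P$.* Let $Q(s,\varphi,z)=\int_0^\varphi\sigma$. It is continuous, since $\sum k\epsilon_k<\infty$, and it is an increasing circle homeomorphism in $\varphi$. Let $P(s,\cdot,z)$ be its inverse. Property (1) is clear. Away from the segment $\Gamma=\{|s|\le1/8,\ \varphi=0\}$, the sum $\sum\chi_k\lambda(kv)\sigma_k$ is locally finite. There $Q$ and $P$ are smooth, with bounds uniform in $z$.

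*Flatness.* For a point near $\Gamma$ but not on it, let $n$ be the largest integer with
$$|\varphi|\le2^{-n},\qquad |s|\le\tfrac18+\tfrac1{n+1}.$$
Then $n\to\infty$ as the point approaches $\Gamma$, and (4.4) gives $\sigma\ge2^{n-o(n)}$.

If the point lies in the support of $\chi_k\sigma_k$, then $k'\le n$, so $k\le n+o(n)$. Hence a derivative of $\sigma$ which has order $l$ in $\varphi$ is $O(2^{(l+1)n+o(n)})$. The derivatives of $Q$ in $(s,z)$ alone are bounded, because $\sum k^l\epsilon_k<\infty$ for all $l$.

In the variable $\varphi'=2^n\varphi$, all derivatives of $Q$ at this point are therefore $O(2^{o(n)})$, while $\partial_{\varphi'}Q\ge2^{-o(n)}$. By the formulas for the derivatives of an inverse function, every derivative of $P$ at the corresponding point is $O(2^{-n+o(n)})$, uniformly in $z$. So $P$ is smooth, its derivatives are bounded, and (2) holds.

*The isomorphism.* In the coordinates $(s,\varphi=P,z,y)$ we have $Y=\hat Y/\sigma$ off $\Gamma$, with invariant density $f\sigma$. The two flows thus have the same return map, and the same induced measure, on the section $s=\pm1/2$.

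The orbit through $(0,\varphi,z)$ leaves this section at $(\varphi-\omega/2,g_-z)$ and returns at $(\varphi+\omega/2,g_+z)$. Where $\sigma\ne1$, the coordinate $z$ is constant along the orbit, $f=1$, and $ds/dt=v/\sigma$. By (4.3), the two return times differ by the coboundary of
$$U(\varphi,z)=c_0\sum_{k\ge k_0}\Big(\int\chi_k\Big)\rho_k(z)\,u_k(\varphi).$$
The supports of the $u_k$ have summable measures, so this is almost everywhere a finite sum. Special flows under measurably cohomologous functions are isomorphic. Since $U$ does not depend on $y$, (3) follows. ∎

By (4.2), the flow $Y$ extends smoothly by zero to $M$, and it is the smooth limit of its truncations $Y_n$. It is Bernoulli for $f\mu$.

The function $f-1$ has compact support and mean zero. So Moser's theorem carries $f\mu$ to $\mu$ by a diffeomorphism isotopic to the identity. Composing the embedding of §4.2 with this diffeomorphism gives an embedding $\iota$ as in Proposition 2.3, for which $\iota_*Y$ is Bernoulli for $\mu$.

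### 4.5. Approximation by periodic flows

It remains to show that $\iota_*Y_n\in\mathcal P$ for each $n$. Fix $n$, and write $\tilde v=\kappa_{n+1}v$ and $\tilde K=\kappa_nK$. We make four successive perturbations. Each is arbitrarily small, respects the symmetry $J$, and is supported over the compact disc $D_n=\operatorname{supp}\kappa_{n+1}$.

1. Replace $a$ by $\tilde a=\frac p{q\omega}\,a$, where $p/q$ is a reduced fraction close to $\omega$.

2. Replace $P$ by $P_\epsilon=(1-\beta(s/\epsilon)\beta(x/\epsilon))P$, using the lift of $P$ which vanishes at $x=0$. By flatness, $P_\epsilon\to P$ as $\epsilon\to0$. Since $P$ has the sign of $x$, we still have $\partial_xP_\epsilon\ge0$.

3. Replace $P_\epsilon$ by $\tilde P=(1-\delta)P_\epsilon+\delta x$. Now $\partial_x\tilde P>0$, and $\tilde P=\delta x$ on the square $|s|,|x|\le\epsilon$.

4. Add to $\tilde K$ the function $K'=\beta(2x/\epsilon)K''(s,z)$. For $0\le s\le\epsilon$, put $K''(s,z)=\ell'(s)\tilde K(\ell(s),z)$, where $\ell$ decreases from $q/2$ to $0$ and is constant near both ends. Extend $K''$ by $K''(-s,Fz)=K''(s,z)$, and by zero elsewhere.

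The last step is small because $K'$ does not depend on $\delta$ and enters (4.1) multiplied by $\Phi_x=\delta$. Let
$$Y'=Y[\tilde v,\ \tilde P-\tilde a,\ \tilde K+K'].$$

**Proposition 4.6.** *For small $\delta$ there is a $J$-equivariant diffeomorphism $\Psi$ of $\Omega$, isotopic to the identity, such that $(\Psi_*Y')\theta=0$.*

*Proof.* We make three changes of coordinates, each equivariant and isotopic to the identity.

*First change.* Replace $x$ by $\varphi=\tilde P$. The function
$$\xi=q(\varphi-\tilde a(s))\pmod1$$
is well defined on $\mathbb T^2$, and it is a first integral of $Y'$.

*Second change.* Let $\eta=q\delta\epsilon/2$, and assume $\eta<1/8$. The annulus $\|\xi\|<\eta$ in $\mathbb T^2$ consists of the closed curves
$$\varphi=\varphi_0+\tilde a(s),\qquad s\in\mathbb R/q\mathbb Z,\qquad |\varphi_0|<\delta\epsilon/2.$$
Each of them meets the support of $K'$ only near $s=0$, and there $K'=K''$. So the motion of $z$ above these curves is an isotopy $G_s$, with $G_0=\mathrm{Id}$, which does not depend on $\varphi_0$.

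On $[0,\epsilon]$, the Hamiltonian $K''$ generates the inverse of the map generated by $\tilde K$ on $[0,q/2]$. Together with the symmetry, this gives
$$G_{\pm q/2}=\mathrm{Id},\qquad G_{-s}=FG_sF.$$
The same holds for the isotopy $G^t_s$ obtained by multiplying both Hamiltonians by $t\in[0,1]$, and $G^0_s=\mathrm{Id}$.

Above the annulus, replace $z$ by $(G_s^{\beta(4\xi/\eta)})^{-1}z$, and leave $z$ unchanged elsewhere. In the new coordinates, $Y'z=0$ whenever $\|\xi\|\le\eta/4$ or $z\notin D_n$.

*Third change.* Let $h$ be a compactly supported diffeomorphism of the rectangle $\{0<\xi<1,\ |\theta|<1\}$, isotopic to the identity and commuting with the central symmetry, such that
$$h(\xi,\theta)=\big(\tfrac{1-\theta}2,\ 2\xi-1\big)$$
near $[\eta/4,1-\eta/4]\times\theta(D_n)$. Write $h(\xi,\theta)=(\xi',\theta')$, and replace $(\varphi,\theta)$ by $(\varphi+(\xi'-\xi)/q,\ \theta')$.

At each point, either both $\xi$ and $\theta$ have zero derivative along $Y'$, or $\theta'$ is locally a function of $\xi$ alone. In both cases $Y'\theta'=0$. ∎

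Proposition 2.3, applied to the embedding $\iota\Psi^{-1}$ and the field $\Psi_*Y'$, gives $\iota_*Y'\in\mathcal P$. Since $\mathcal P$ is closed, $\iota_*Y\in\mathcal P$. Bernoulli flows are mixing, so together with Section 3 this proves Theorem 1.1. ∎

## 5. Bernoulli perturbations of rotations

We prove Theorem 1.2. Let $X$ generate an effective circle action. In case (a) this is the given action divided by its kernel, which keeps $\alpha$ Liouville. In case (b) it is any circle subgroup of $\mathbb T^k$.

### 5.1. An equivariant version of the construction

We need a second circle action, with generator $X_0$, which commutes with $X$ on an invariant region $U$.

- In case (b), take $U=M$ and a complementary circle in a two-dimensional subtorus.
- In case (a), take $U=\mathbb T\times\mathbb B$, where $\mathbb B$ is a Euclidean ball embedded in $O$ with its volume, and let $X_0$ rotate the first two coordinates of $\mathbb B$. By Lemma 2.1(1), an isotopy makes $\mu(U)$ as close to $1$ as we wish.

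Since $m\ge5$, we can write $\Omega=\Omega'\times\mathbb T$, where the last factor has the coordinate $y_d$. Here $\Omega'\subset V'$ are the manifolds of §2.3 in dimension $m-1$. As reference embedding use $\Omega\subset V'\times\mathbb T\subset U$, with $X=\partial_{y_d}$ and $X_0=c\,\partial_\tau$.

All the fields and changes of coordinates of Section 4 commute with translations in $y_d$. With the equivariant form of Lemma 2.1, we therefore obtain a Bernoulli flow $Y$ on $M$ which commutes with $X$ and is a limit of fields $Y'$ as in §4.5.

The proof of Proposition 2.3 applies on $V'\times\mathbb T$, with $X_0$ in the role of $X$, and both conjugacies in that proof commute with $X$. After an equivariant volume preserving conjugation of $Y'$, it gives the following.

(∗) *Every sequence of nonzero numbers tending to $0$ has a subsequence $\gamma_i$ such that $(G_i)_*(\gamma_iX_0)\to Y'$ on $U$. The $G_i$ preserve $\mu$, commute with $X$, and are supported in a fixed compact subset of $U$.*

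The same holds for $tY'$.

For $t\neq0$ and any real $c$, the flow $cX+tY$ is isomorphic to $c\,\partial_{y_d}+t\hat Y$, by Proposition 4.5(3). On each Fourier mode in $y_d$, the first term only shifts the spectrum. So this flow is a weakly mixing torus extension of $tW$, and it is Bernoulli by [R].

### 5.2. Proof of density

In case (b), property (∗) with rational $\gamma_i$ gives $X+tY\in\mathcal P$. As $t\to0$, these Bernoulli flows tend to $X$. The rational multiples of the fields $X$, together with their conjugates, are dense in $\mathcal P$. This proves (b).

In case (a), a double full turn is a contractible loop in $SO(m-1)$. So there is a smooth family of loops $R(\cdot,\varrho):\mathbb T\to SO(m-1)$ such that $R(y,\varrho)=X_0^{2y}$ for $\varrho\le\varrho_0$, and $R(y,\varrho)=\mathrm{Id}$ for $\varrho$ near the radius of $\mathbb B$. Take $\varrho_0$ so that the compact set in (∗) lies in $\{|p|<\varrho_0\}$.

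The map $h_q(y,p)=(y,R(qy,|p|)\,p)$ preserves $\mu$ and extends to $M$ by the identity. We have
$$\|h_qS_\alpha h_q^{-1}-S_\alpha\|_{C^l}\le C_l\,q^l\,\|q\alpha\|.$$
Since $\alpha$ is Liouville, the right side tends to $0$ for every $l$ along a sequence $q_i$.

On $\{|p|\le\varrho_0\}$, the map $h_{q_i}S_\alpha h_{q_i}^{-1}$ is the time one map of $\alpha X+\gamma_iX_0$, with $\gamma_i=\pm2\|q_i\alpha\|$. Conjugating by the diffeomorphisms in (∗) gives $S_\alpha\circ(Y')^t\in\mathcal A_\alpha$. Hence $S_\alpha\circ Y^t\in\mathcal A_\alpha$.

These maps are Bernoulli for $t\ne0$, and they tend to $S_\alpha$ as $t\to0$. Their conjugates are therefore dense in $\mathcal A_\alpha$. ∎

## 6. Other directions and open problems

The time one maps of our flows are Bernoulli limits of periodic diffeomorphisms for all $m\ge4$. On surfaces such limits are excluded by [K2]. For diffeomorphisms our results leave a gap.

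**Problem 6.1.** Can a Bernoulli diffeomorphism of a three-manifold be a smooth limit of periodic diffeomorphisms? Does Theorem 1.2(a) hold for $m=3$ and $m=4$?

The constructions also depend on flat functions, both at the stopping set and at the boundary of the disc.

**Problem 6.2.** For a real analytic circle action, can the flow in Theorem 1.1(b) be real analytic?

## References

[AK] D. V. Anosov, A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, *Trans. Moscow Math. Soc.* 23 (1970).

[BFK] M. Brin, J. Feldman, A. Katok, Bernoulli diffeomorphisms and group extensions of dynamical systems with non-zero characteristic exponents, *Ann. of Math.* 113 (1981).

[BP] L. Barreira, Ya. Pesin, Smooth ergodic theory and nonuniformly hyperbolic dynamics, in *Handbook of Dynamical Systems*, vol. 1B, Elsevier, 2006.

[F] B. Fayad, Analytic mixing reparametrizations of irrational flows, *Ergodic Theory Dynam. Systems* 22 (2002).

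[FK] B. Fayad, A. Katok, Constructions in elliptic dynamics, *Ergodic Theory Dynam. Systems* 24 (2004), 1477–1520.

[FS] B. Fayad, M. Saprykina, Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary, *Ann. Sci. École Norm. Sup.* 38 (2005), 339–364.

[GK] M. Gerber, A. Katok, Smooth models of Thurston's pseudo-Anosov maps, *Ann. Sci. École Norm. Sup.* 15 (1982).

[HPT] H. Hu, Ya. Pesin, A. Talitskaya, Every compact manifold carries a hyperbolic Bernoulli flow, in *Modern Dynamical Systems and Applications*, Cambridge Univ. Press, 2004.

[K1] A. Katok, Bernoulli diffeomorphisms on surfaces, *Ann. of Math.* 110 (1979).

[K2] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

[Ko] A. V. Kochergin, Mixing in special flows over a shifting of segments and in smooth flows on surfaces, *Mat. Sb.* 96 (1975).

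[LLL] M. Li, C. Liang, X. Liu, A closing lemma for non-uniformly hyperbolic singular flows, *Comm. Math. Phys.* 405 (2024).

[M] J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).

[P] Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, *Russian Math. Surveys* 32 (1977).

[R] D. Rudolph, Classifying the isometric extensions of a Bernoulli shift, *J. Analyse Math.* 34 (1978).

[S] S. Smale, Diffeomorphisms of the 2-sphere, *Proc. Amer. Math. Soc.* 10 (1959).

[W] F. W. Wilson, On the minimal sets of non-singular vector fields, *Ann. of Math.* 84 (1966).

[WYZ] J. Wang, P. Yu, Q. Zhou, Smooth mixing pseudo-rotations of the disc, arXiv:2612.39671.
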